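\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{exmp}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{quest}[lemma]{Question}
\newtheorem{rmk}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\att}{\mathtt{a}}
\newcommand{\btt}{\mathtt{b}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lg}{\operatorname{lg}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\diam}{\operatorname{diam}}
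\newcommand{\id}{\mathrm{id}}
\newcommand{\Al}{\mathrm{Al}}

\title{The Growth of Primitives in Bounded Cohomology of the Free Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A bounded cocycle of degree $n\geq 2$ on a non-abelian free group $F$ always has a primitive, and its bounded class vanishes when some primitive is bounded. We determine how fast primitives have to grow. There is always one that grows at most like the $(n-2)$-fold iterated logarithm of the word length, and in each degree some real cocycle admits nothing better. In particular, the cup product of any two quasimorphism classes has a primitive of growth $\log\log$. The lower bound comes from an explicit suspension, which embeds $\Hrm^n_b(F,\R)$ as a direct summand of $\Hrm^{n+1}_b(F,\R)$. The suspension also shows that the annihilator of the cup product contains $\ell^\infty$ in every degree $n\geq2$.
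\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-abelian free group of finite rank. Its bounded cohomology $\Hrm^n_b(F,\R)$ is infinite dimensional for $n=2$, by the counting quasimorphisms of Brooks \cite{Brooks}, and for $n=3$, by the volume classes of Yoshida and Soma \cite{Yoshida,Soma97}. See \cite{Frigerio} for background. Higher degrees have proved much harder. Non-vanishing in degree four was announced in \cite{Kastenholz}, but the more recent papers \cite{Brandenbursky,FM} still treat the problem as open.

The obvious candidates in high degree are cup products, and the known theorems about them are vanishing theorems. Heuer \cite{Heuer} and Bucher--Monod \cite{BM18} treated Brooks quasimorphisms, and \cite{Heuer} also covers those of Rolli. These results were extended in \cite{AB,Marasco,FM}. Most recently, Bucher and Frigerio \cite{BF} showed that volume classes annihilate all bounded classes of positive degree. They deduced that the annihilator of the cup product on $F$ is infinite dimensional in degree three, as it is in degree two.

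These papers construct a bounded primitive for a cocycle of a special form. Now \emph{every} cocycle of degree $n\geq 2$ on $F$ has a primitive. For a bounded cocycle, the telescoping sum on which \cite{Heuer} is modelled gives one that grows linearly in the word length. How far can this growth be reduced when nothing is assumed about the cocycle? We answer this in all degrees. For $t\geq1$ put
\[
\Lg_0(t)=t,\qquad \Lg_{j+1}(t)=1+\log \Lg_j(t),
\]
so that $\Lg_j$ is asymptotic to the $j$-fold iterated logarithm. The \emph{length} of a tuple $(g_1,\dots,g_k)$ of elements of $F$ is $|g_1|+\dots+|g_k|$.

\begin{theorem}\label{thm:growth}
Let $n\geq2$.
\begin{enumerate}
\item There is a constant $C_n$ such that every bounded $n$-cocycle $\omega$ on $F$, with values in any normed $F$-module, has a primitive $\beta$ with
\[
\|\beta(g_1,\dots,g_{n-1})\|\leq C_n\,\|\omega\|_\infty\,\Lg_{n-2}(L)
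\]
for all $L\geq1$ and all tuples of length at most $L$.
\item There are a bounded real $n$-cocycle $\omega$ on $F$ and $c>0$ such that every primitive $\beta$ of $\omega$ satisfies
\[
\max_{|g_1|+\dots+|g_{n-1}|\leq L}|\beta(g_1,\dots,g_{n-1})|\geq c\,\Lg_{n-2}(L)
\]
for all large $L$.
\end{enumerate}
\end{theorem}

The optimal rates in degrees $2,3,4,5,\dots$ are therefore $L$, $\log L$, $\log\log L$, $\log\log\log L$, and so on. Part (2) implies that $\Hrm^n_b(F,\R)\neq0$. Part (1) explains why this is hard to see: chains that detect a class of degree $n$ with precision $1/K$ must contain words whose length is a tower of $n-2$ exponentials in $K$. In particular the iteration of an automorphism, which detects volume classes with words of exponential length, cannot work in the same way beyond degree three. The same rates are the optimal $\ell^1$-filling constants of the bar complex; see Remark \ref{rmk:filling}.

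For arbitrary quasimorphisms $\phi,\psi$, part (1) gives $\delta\phi\smile\delta\psi$ a primitive of growth $\log\log L$, whereas the evident primitive $\phi\smile\delta\psi$ may grow linearly. So the vanishing theorem of \cite{Heuer} holds for all quasimorphisms up to a double logarithm.

Part (2) rests on an operation that raises the degree.

\begin{theorem}\label{thm:suspension}
For every $n\geq2$ there are linear maps, bounded for the canonical seminorms,
\[
\Hrm^n_b(F,\R)\xrightarrow{\ \mathsf S\ }\Hrm^{n+1}_b(F,\R)\xrightarrow{\ \mathsf R\ }\Hrm^n_b(F,\R)
\qquad\text{with}\qquad \mathsf R\circ\mathsf S=\id .
\]
\end{theorem}

We call $\mathsf S$ the \emph{suspension}. It is given by a finite formula, which reads a word as a system of brackets and evaluates a cocycle on the brackets that enclose the cuts. It transports known phenomena upwards. For instance, Soma's non-zero classes of zero seminorm in degree three \cite{Soma98} give such classes in all higher degrees. Suspending Brooks cocycles extends the results of \cite{AB,BF} on the annihilator to all degrees.

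\begin{theorem}\label{thm:annihilator}
For every $n\geq2$ there is a linear map $\ell^\infty(\N)\to\Hrm^n_b(F,\R)$, bi-Lipschitz for the canonical seminorm, such that every class $\alpha$ in its image satisfies $\alpha\smile\gamma=0$ for all $\gamma\in\Hrm^q_b(F,V)$, all $q\geq1$ and all normed $F$-modules $V$.
\end{theorem}

We use three tools from earlier work: the telescoping sum of \cite{Heuer}, the aligned chains of Bucher and Monod \cite{BM19}, and the coning argument of \cite{BF}. Both halves of Theorem \ref{thm:growth} trade one degree for one exponential, by passing between the positions in a word and its scales. This is analogous to the stepping-up lemma of Erd\H{o}s and Hajnal in Ramsey theory \cite{GRS}, and to the recursions for range queries in \cite{Yao,AS}.

The cocycles in Theorem \ref{thm:growth}(2) are not constructed as products. We do not decide here whether products have bounded primitives, and we leave the following open.

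\begin{quest}
What is the optimal growth of primitives for cup products of two quasimorphism classes on $F$?
\end{quest}

\subsection*{Organisation}
Section \ref{sec:prelim} fixes notation and reduces from the group to words. Section \ref{sec:upper} proves Theorem \ref{thm:growth}(1); the idea is explained in Subsection \ref{subsec:idea}. Section \ref{sec:suspension}, which is independent of Section \ref{sec:upper}, constructs the suspension and proves Theorem \ref{thm:suspension}. Theorems \ref{thm:growth}(2) and \ref{thm:annihilator} are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We fix a basis $\Sc$ of $F$ and two distinct letters $\att,\btt\in\Sc$. We put $\Bc=\{\att,\btt\}$ and $\N=\{0,1,\dots\}$. Normed $F$-modules carry isometric actions. Chain complexes are real, come with a basis, and carry the $\ell^1$-norm. A map of complexes is \emph{bounded} if it is bounded in each degree. The letter $C$ denotes constants that may change from line to line and may depend on the degree.

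The functions $\Lg_j$ are concave and strictly increasing. They satisfy $\Lg_{i+j}=\Lg_i\circ\Lg_j$, $1\leq\Lg_j(t)\leq t$, and $\Lg_j(Ct)\leq C\Lg_j(t)$ for $C\geq1$.

For a set $X$, let $O_*(X)$ be the oriented chain complex of the full simplex on $X$. Thus permuting a tuple multiplies it by the sign, and tuples with a repetition vanish. If $l,r$ are maps from the vertices of an ordered complex to $X$, the \emph{prism}
\begin{equation}\label{eq:prism}
P(v_0,\dots,v_j)=\sum_{i=0}^j(-1)^i(l(v_0),\dots,l(v_i),r(v_i),\dots,r(v_j))
\end{equation}
satisfies $\partial P+P\partial=r_*-l_*$.

\subsection{Bounded cohomology and the cup product}
Let $\widetilde C_n(F)$ have basis $F^{n+1}$, with the simplicial boundary. Its coinvariants form the bar complex $C_n(F)$, where $[g_1|\dots|g_n]$ is the class of $(1,g_1,g_1g_2,\dots)$. We write $\partial=\sum(-1)^id_i$. A cochain with values in $V$ is an equivariant linear map $\widetilde C_n(F)\to V$, and $\delta\omega=\omega\circ\partial$. The bounded cochains compute $\Hrm^*_b(F,V)$. For real $\omega$, the cup product is
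\[
(\omega\smile\gamma)(x_0,\dots,x_{n+q})=\omega(x_0,\dots,x_n)\,\gamma(x_n,\dots,x_{n+q}).
\]

For a finite alphabet $\Ac$, let $\Ac^*$ be the free monoid. The complex $C_n(\Ac^*)$ has as basis the \emph{simplices} $[u_1|\dots|u_n]$ of non-empty words, with the bar differential. A tuple with an empty entry is read as $0$. This is the normalised bar complex, so homomorphisms of free monoids induce chain maps. We define $\Hrm_b^*(\Ac^*)$ using bounded real cochains on it.

The \emph{positions} of a word $w$ are the $|w|+1$ places before, between and after its letters. An increasing tuple of positions cuts out a simplex. This defines a chain map from $O_*(\{0,\dots,|w|\})$ to $C_*(\Ac^*)$, which we use without comment.

\subsection{Three ways to fill cycles}
The \emph{hull} of a finite set $\sigma\subset\Z$ is $[\min\sigma,\max\sigma]$. A linear map on $O_*(\Z)$ is \emph{local} if it sends each simplex to a chain supported in its hull. The first example is the telescoping sum. It is zero on vertices, and for $k\geq1$ and $x_0<\dots<x_k$ it is
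\[
h^0(x_0,\dots,x_k)=-\sum_{x_0\leq i<x_1}(i,i+1,x_1,\dots,x_k).
\]
Expanding the boundaries gives
\begin{equation}\label{eq:telescope}
\partial h^0+h^0\partial=\id-\pi,
\end{equation}
where $\pi$ fixes vertices, subdivides each edge into unit edges, and is zero in degrees at least two. We have $\|h^0\sigma\|\leq\diam\sigma$. The average of $h^0$ and its conjugate by a reflection has the same properties and commutes with all isometries of $\Z$.

In the next two lemmas, $K_*$ is either $O_*(\N)$ or $\widetilde C_*(F)$.

\begin{lemma}\label{lem:cone}
A bounded chain map $f\colon K_*\to K_*$ that fixes the vertices is homotopic to the identity by a bounded homotopy. The homotopy is local, or equivariant, if $f$ is.
\end{lemma}

\begin{proof}
Put $H=0$ on vertices. Inductively, let $H\sigma$ be the cone from the first vertex of $\sigma$ over the cycle $\sigma-f\sigma-H\partial\sigma$. Then $\partial H+H\partial=\id-f$, and coning does not increase norms.
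\end{proof}

\begin{lemma}\label{lem:carrier}
Let $Y$ be an augmented complex whose boundary matrices have entries $0,\pm1$. Suppose that each simplex $\sigma$ of $K_*$ is assigned an acyclic subcomplex $Y(\sigma)$, spanned by a number of basis elements that is bounded in terms of the degree of $\sigma$. Suppose that $Y(\sigma')\subset Y(\sigma)$ for faces $\sigma'$ of $\sigma$.

Let $\Phi$ be a bounded augmentation-preserving chain map to $Y$ with $\Phi\sigma\in Y(\sigma)$, defined on a simplicial subcomplex that contains all vertices. Then $\Phi$ extends to $K_*$ with the same properties. For $K_*=\widetilde C_*(F)$ the extension is equivariant if the data are.
\end{lemma}

\begin{proof}
In each degree there are finitely many isomorphism types of based complexes $Y(\sigma)$. So every reduced cycle $z$ in $Y(\sigma)$ bounds a chain of norm at most $C\|z\|$ there. Inductively let $\Phi\sigma$ be such a filling of $\Phi\partial\sigma$. Since $F$ acts freely on $F^{n+1}$, we may choose one filling per orbit.
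\end{proof}

\subsection{Aligned chains}\label{subsec:aligned}
A tuple in $F$ is \emph{aligned} if it lies on a geodesic of the Cayley tree. It is \emph{straight} if its entries are moreover distinct and occur in order. Aligned tuples span a subcomplex $\Al_*\subset O_*(F)$. The formula
\[
\iota(x_0,\dots,x_n)=\tfrac12\big((x_0,\dots,x_n)+(-1)^{n(n+1)/2}(x_n,\dots,x_0)\big)
\]
for straight tuples defines a chain map $\iota\colon\Al_*\to\widetilde C_*(F)$. The following lemma is due to Bucher and Monod \cite{BM19}.

\begin{lemma}\label{lem:aligned}
There is a bounded equivariant chain map $\varphi\colon\widetilde C_*(F)\to\Al_*$ that sends each aligned tuple to the corresponding oriented simplex, and each tuple to a chain supported in its convex hull.
\end{lemma}

\begin{proof}
Let $V(\sigma)$ consist of the entries of $\sigma$ and the branch points of their convex hull. Its size is bounded in terms of the degree, and it is the vertex set of a tree structure on the convex hull. Let $Y(\sigma)$ be spanned by the aligned simplices in $V(\sigma)$. The symmetrised telescoping sum, applied along the geodesics of this tree, deforms $Y(\sigma)$ onto the tree. So $Y(\sigma)$ is acyclic and Lemma \ref{lem:carrier} applies.
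\end{proof}

Put $\varrho=\iota\varphi$. By Lemma \ref{lem:cone}, it is boundedly and equivariantly homotopic to the identity. It takes values in straight tuples. Their classes are the simplices $[g_1|\dots|g_n]$ with $g_i\neq1$ and no cancellation in $g_1\cdots g_n$. Hence we may also view $\varrho$ as a chain map $C_*(F)\to C_*((\Sc^\pm)^*)$, and it does not increase lengths. In the other direction, evaluating words gives a chain map $e\colon C_*((\Sc^\pm)^*)\to C_*(F)$.

Let $d\colon(\Sc^\pm)^*\to\Bc^*$ delete all letters other than $\att$ and $\btt$. For a bounded cochain $\omega$ of positive degree on $\Bc^*$ we put
\[
\omega^\sharp=2\,\omega\circ d_*\circ\varrho .
\]
This is a bounded cochain on $F$, and $\sharp$ commutes with $\delta$. The restriction of $\omega^\sharp$ to $C_*(\Bc^*)\subset C_*(F)$ is $\omega$, because $d_*$ kills the reversed simplex in the formula for $\iota$.

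\section{Constructing the slowly growing primitive}\label{sec:upper}

By Subsection \ref{subsec:aligned}, it is enough to solve a problem about the line that does not mention words.

\begin{defn}
Let $m\geq1$. An \emph{$m$-contraction} is a family of local maps $h\colon O_k(\Z)\to O_{k+1}(\Z)$, for $k\geq m$, such that $\partial h+h\partial=\id$ on $O_k(\Z)$ for all $k\geq m+1$.
\end{defn}

\begin{prop}\label{prop:line}
For every $m\geq1$ there is an $m$-contraction that commutes with the isometries of $\Z$ and satisfies $\|h\sigma\|\leq C\Lg_{m-1}(\diam\sigma)$ for every simplex $\sigma$ of degree $k\geq m$. Here $C$ depends only on $k$ and $m$.
\end{prop}

\subsection{Idea of the proof}\label{subsec:idea}
An interval of length $L$ has about $\log L$ dyadic scales. We replace a simplex, at bounded cost, by a chain built from nested dyadic intervals. The interval nearest to an end of the simplex may stick out of its hull, and then only one of its endpoints may be used. So there are three kinds of terms: left endpoints of nested intervals, right endpoints, and the prism between the two. A sequence of nested intervals is a simplex on the line of scales, and there we can apply a contraction that we already know. This gains one logarithm. The price is one degree, since a prism of dimension $k$ comes from a simplex of dimension $k-1$.

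\subsection{The dyadic complex}
A \emph{dyadic interval} of \emph{level} $t\in\N$ is a set $J=[a2^t,(a+1)2^t)$ with $a\in\N$. Its endpoints are $l(J)=a2^t$ and $r(J)=(a+1)2^t$. Let $N_*$ be the complex whose basis is the set of chains $\tau=(J_0\subsetneq\dots\subsetneq J_j)$. Let $I_*$ have basis $\mathsf L,\mathsf R$ in degree zero and $\mathsf M$ in degree one, with $\partial\mathsf M=\mathsf R-\mathsf L$. By \eqref{eq:prism} there is a bounded chain map
\[
\ev\colon I\otimes N\to O_*(\N),\qquad
\mathsf L\otimes\tau\mapsto l_*\tau,\quad
\mathsf R\otimes\tau\mapsto r_*\tau,\quad
\mathsf M\otimes\tau\mapsto P\tau .
\]
The \emph{points} of these three basis elements are, respectively, the left endpoints, the right endpoints, and all endpoints of the intervals in $\tau$.

We add some cells of low dimension. Let $J$ have positive level and halves $J',J''$. Let $Y_J\subset I\otimes N$ be spanned by the elements $c\otimes\tau$ with $\tau$ one of $(J)$, $(J')$, $(J'')$, $(J',J)$, $(J'',J)$. Let $D_J$ be a new copy of the oriented complex of the triangle on the endpoints and the midpoint of $J$. Then $\ev$ gives a chain map $\ev_J\colon Y_J\to D_J$. Let
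\[
Z_J=Y_J\oplus\widehat Y_J\oplus D_J,\qquad \partial\hat y=\ev_J(y)-y-\widehat{\partial y},
\]
be its mapping cylinder, where $\hat y$ has degree one more than $y$.

Let $X$ be obtained from $I\otimes N$ by attaching every $Z_J$ along $Y_J$. We call the new basis elements \emph{extra}. The points of $\hat y$ are those of $y$, and the points of a simplex of $D_J$ are its vertices. We extend $\ev$ to a chain map on $X$, by the natural map on $D_J$ and by zero on $\widehat Y_J$. The extra elements have degree at most three. Those of degree three are the $\hat y$ with $y=\mathsf M\otimes(J',J)$ or $y=\mathsf M\otimes(J'',J)$.

For a finite non-empty $\sigma\subset\N$, call $J$ \emph{branching} if both of its halves meet $\sigma$. Let $\Tc(\sigma)$ consist of the branching intervals, their halves, and the intervals $[x,x+1)$ with $x\in\sigma$. Let $X(\sigma)$ be spanned by those basis elements whose points all lie in the hull of $\sigma$, and which either have the form $c\otimes\tau$ with $\tau\subset\Tc(\sigma)$ or belong to $Z_J$ with $J$ branching. This is a subcomplex, and it increases with $\sigma$. There are $|\sigma|-1$ branching intervals, so the size of $X(\sigma)$ is bounded in terms of $|\sigma|$.

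\begin{lemma}\label{lem:acyclic}
The complex $X(\sigma)$ is acyclic.
\end{lemma}

\begin{proof}
If $\sigma=\{x\}$, then $X(\sigma)$ is the single vertex $\mathsf L\otimes([x,x+1))$. Let $|\sigma|\geq2$. For a based subcomplex $Y\subset X$, write $Y'$ for the span of its basis elements with all points in the hull of $\sigma$.

Under inclusion, $\Tc(\sigma)$ is a rooted tree whose root is branching. The children of a branching interval are its halves. Any other non-minimal element has exactly one child. Apply the telescoping sum along the vertical paths of this tree, tensor it with the identity of $I$, and extend it by zero on the extra elements. This homotopy preserves $X(\sigma)$, because the left endpoint of an intermediate interval lies between the left endpoints of the outer two, and likewise on the right. By \eqref{eq:telescope}, it deforms $X(\sigma)$ onto the union of the following pieces, one for each non-minimal $J\in\Tc(\sigma)$.
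\begin{itemize}
\item If $J$ is branching, the piece is $Z_J'$. This is the mapping cylinder of $Y_J'\to D_J'$. The midpoint of $J$ lies in the hull, so $D_J'$ is a non-empty simplex and $Z_J'$ is acyclic.
\item If $J$ has the single child $K$, the piece is $Q'$, where $Q$ is the square $I\otimes(K,J)$ together with its faces.
\end{itemize}
An element of $\Tc(\sigma)$ other than the root contains a point of $\sigma$ and misses another. So at least one of its endpoints lies in the hull. Moreover, in the second case, if $l(J)$ lies in the hull then so does $l(K)$, and likewise for $r$. Hence $Q'$ is the whole square, or two adjacent sides, or one side. So it is acyclic.

Attach the pieces starting from the root. The piece of $J$ meets the earlier ones in the part of $I\otimes(J)$ with points in the hull, which is a vertex or an edge. By Mayer--Vietoris, the union is acyclic.
\end{proof}

By Lemma \ref{lem:carrier} there is a bounded chain map $\Phi\colon O_*(\N)\to X$ with $\Phi\sigma\in X(\sigma)$. The map $\ev\Phi$ is bounded and local, and it fixes vertices. So Lemma \ref{lem:cone} gives a bounded local $H$ with
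\begin{equation}\label{eq:H}
\partial H+H\partial=\id-\ev\Phi .
\end{equation}

\subsection{Proof of Proposition \ref{prop:line}}
For $m=1$ we take the symmetrised telescoping sum. Suppose that $h$ is as required for some $m\geq1$.

For $\tau=(J_0,\dots,J_j)$, the level identifies the dyadic intervals between $J_0$ and $J_j$ with an interval of integers. These identifications are compatible with faces. As $h$ is local, it therefore acts on $N_j$ for $j\geq m$. For $k\geq m+1$ define $\kappa\colon X_k\to X_{k+1}$ by
\[
\kappa(c\otimes\tau)=(-1)^{\deg c}\,c\otimes h\tau,
\]
and by zero on the extra elements. We claim that
\begin{equation}\label{eq:kappa}
\ev\circ(\partial\kappa+\kappa\partial)=\ev\qquad\text{on $X_k$ for $k\geq m+2$.}
\end{equation}
For an element $c\otimes\tau$ of such a degree, $\tau$ has degree at least $m+1$, and so $(\partial\kappa+\kappa\partial)(c\otimes\tau)=c\otimes\tau$. An extra element occurs only if $k=3$. It is then $\hat y$ with $y=\mathsf M\otimes\tau$, where $\tau$ joins consecutive levels. Locality forces $h\tau=0$. So $\kappa\partial\hat y=0$, and both sides of \eqref{eq:kappa} vanish on $\hat y$. This proves the claim.

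On $O_k(\N)$, for $k\geq m+1$, put
\[
h'=H+\ev\kappa\Phi .
\]
By \eqref{eq:H} and \eqref{eq:kappa}, we have $\partial h'+h'\partial=\id$ in degrees at least $m+2$. The map $h'$ is local, since the points occurring in $c\otimes h\tau$ lie between points of $c\otimes\tau$. Let $t(\sigma)\geq1$ be the level of the smallest dyadic interval containing $\sigma$. All levels in $\Tc(\sigma)$ lie in $[0,t(\sigma)]$, so
\begin{equation}\label{eq:levelbound}
\|h'\sigma\|\leq C\Lg_{m-1}(t(\sigma)).
\end{equation}

It remains to average over translations. Let $\sigma$ have diameter $D\geq1$, let $2^s>\max\sigma$, and choose $a$ uniformly in $\{0,\dots,2^s-1\}$. Then $t(\sigma+a)\leq s+1$. Also, $t(\sigma+a)>t$ holds exactly when $(\min\sigma+a,\max\sigma+a]$ contains a multiple of $2^t$. For $t\leq s$ this has probability at most $D2^{-t}$. So the mean of $t(\sigma+a)$ is at most
\[
\sum_{t\geq0}\min(1,D2^{-t})\leq\log_2D+3\leq3\Lg_1(D).
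\]
Let $h_s\sigma$ be the mean of the chains $h'(\sigma+a)$, each translated back by $-a$. By \eqref{eq:levelbound} and concavity, $\|h_s\sigma\|\leq C\Lg_m(D)$.

The chains $h_s\sigma$ lie in a fixed finite-dimensional space, so they converge along a fixed non-principal ultrafilter. The limit is local and satisfies the same identity and the same bound. It commutes with translations: the chain $h_s(\sigma+1)$ differs from the translate of $h_s\sigma$ by two terms of norm $O(s2^{-s})$. So it extends to an $(m+1)$-contraction on $\Z$. Averaging it with its conjugate by a reflection completes the induction.\qed

\subsection{Proof of Theorem \ref{thm:growth}(1)}\label{subsec:upperproof}
Let $h$ be given by Proposition \ref{prop:line} for $m=n-1$. An aligned simplex spans a segment, which is isometric to an interval of integers. As $h$ is local and commutes with isometries, it acts equivariantly on $\Al_k$ for $k\geq n-1$. Let $H'$ be a bounded equivariant homotopy with $\partial H'+H'\partial=\id-\iota\varphi$, and put
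\[
G=H'+\iota h\varphi .
\]
Then $\partial G+G\partial=\id$ on $\widetilde C_n(F)$. If $(g_1,\dots,g_{n-1})$ has length at most $L$, then the convex hull of $\sigma=(1,g_1,g_1g_2,\dots)$ has diameter at most $L$. So $\|G\sigma\|\leq C\Lg_{n-2}(L)$. For a bounded $n$-cocycle $\omega$, the cochain $\beta=\omega\circ G$ therefore has the required growth, and
\[
\delta\beta=\omega\circ G\partial=\omega-\omega\circ\partial G=\omega .\qed
\]

\section{The suspension}\label{sec:suspension}

Fix a finite alphabet $\Ac$. We construct a chain map $\Psi$ from $C_*(\Bc^*)$ to $C_*(\Ac^*)$ that lowers the degree by one, and then a right inverse that is almost a chain map.

\subsection{Tiles}\label{subsec:tiles}
Put $p=|\Ac|+1$ and identify $\Ac$ with the non-zero elements of $\Z/p$. Consider opening brackets $\langle_x$ and closing brackets $\rangle_y$, with indices $x,y\in\Z/p$. A word in brackets is \emph{balanced} if it is correctly matched when the indices are ignored. Number the $2p$ brackets and encode the $j$-th as $\att\att\btt^j\att\btt$. Each code word ends in $\btt$ and contains $\att\att$ only at its start. So two occurrences of code words that share a letter coincide.

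\begin{defn}
A \emph{tile} in a word $w\in\Bc^*$ is an occurrence of the code of $\langle_x\,v\,\rangle_y$, where $v$ is balanced and possibly empty. Its \emph{label} is the letter $x+y\in\Ac$, or the empty word if $x+y=0$. A tile \emph{surrounds} a set of positions if they all lie strictly between its ends.
\end{defn}

Two tiles that share a letter are matched pairs in a common word of brackets. Hence \emph{any two tiles are nested or disjoint}, and distinct tiles have distinct first letters.

Let $s$ be a simplex of degree $n+1\geq2$, cut out of a word by the positions $x_0<\dots<x_{n+1}$. Put $\tau=(x_1,\dots,x_n)$. Consider the poset of non-empty subsets of $\tau$, with an additional largest element $\infty$. Let $\Jc(Y)$ be the set of tiles in $[x_0,x_{n+1}]$ that surround $Y$, and put $\Jc(\infty)=\emptyset$. Each $\Jc(Y)$ is totally ordered, and for $Y\leq Y'$ the set $\Jc(Y')$ is a final segment of it. Let $g(Y,Y')\in\Ac^*$ be the product of the labels in $\Jc(Y)\setminus\Jc(Y')$, from the smallest tile to the largest. Then $g(Y,Y')g(Y',Y'')=g(Y,Y'')$, so
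\[
g_*(Y_0,\dots,Y_j)=[g(Y_0,Y_1)|\dots|g(Y_{j-1},Y_j)]
\]
is a chain map from the nerve of the poset to $C_*(\Ac^*)$.

The barycentric subdivision $\sd\tau$ is the sum over all permutations $\theta$ of
\[
\operatorname{sgn}(\theta)\,(\{x_{\theta1}\},\{x_{\theta1},x_{\theta2}\},\dots,\tau).
\]
It commutes with $\partial$, and $\sd\tau=(-1)^{n-1}(\sd\partial\tau,\tau)$ for $n\geq2$. Here $(\,\cdot\,,v)$ denotes appending the vertex $v$. We define
\[
\Psi s=g_*(\sd\tau,\infty)\in C_n(\Ac^*).
\]
This depends only on the simplex $s$, and $\|\Psi s\|\leq n!$.

\begin{exmp}
For $n=1$, the chain $\Psi[u_0|u_1]$ is the word of labels of the tiles that are broken by the cut. So for a homomorphism $\chi\colon\Ac^*\to\R$, the cochain $\chi\circ\Psi$ is the coboundary of a weighted sum of Brooks counting functions. For $n=2$ we have
\[
\Psi[u_0|u_1|u_2]=[w_1|w_{12}]-[w_2|w_{12}],
\]
where $w_1$, $w_2$ and $w_{12}$ record the tiles surrounding only $x_1$, only $x_2$, and both.
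\end{exmp}

\begin{prop}\label{prop:psi}
We have $\partial\Psi=-\Psi\partial$ on $C_{n+1}(\Bc^*)$ for $n\geq2$.
\end{prop}

\begin{proof}
Write $\tau_i$ for $\tau$ with $x_i$ removed. Then
\[
\partial\Psi s=g_*(\sd\partial\tau,\infty)+(-1)^ng_*\sd\tau
=-\sum_{i=1}^n(-1)^i\Psi d_is+\sum_{i=1}^n(-1)^ig_*(\sd\tau_i,\tau).
\]
For $1<i<n$ we have $\Jc(\tau_i)=\Jc(\tau)$, so the $i$-th term of the last sum vanishes. It remains to show that $g_*(\sd\tau_1,\tau)=\Psi d_0s$ and $g_*(\sd\tau_n,\tau)=\Psi d_{n+1}s$. The two proofs are symmetric, and we give the first.

The set $\Jc(\tau_1)\setminus\Jc(\tau)$ consists of the tiles in $[x_1,x_{n+1}]$ that surround $\tau_1$. If it is empty, then every term on either side has an empty last entry. Otherwise, let $J$ belong to it. It suffices to show that for every non-empty $Y\subset\tau_1$, the set $\Jc(Y)\setminus\Jc(\tau)$ consists of the tiles in $[x_1,x_{n+1}]$ that surround $Y$. Such tiles clearly belong to it. Conversely, a tile $K\in\Jc(Y)\setminus\Jc(\tau)$ is nested with $J$. If $K\subset J$, then $K$ lies in $[x_1,x_{n+1}]$. If $K\supset J$, then $K$ surrounds $\tau_1$ but not $\tau$, and again it lies in $[x_1,x_{n+1}]$.
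\end{proof}

The proof uses only that tiles are nested or disjoint. It works for any labelling of the tiles of a given word.

\subsection{An approximate inverse}
The right inverse sends a simplex to the prism over nested blocks in a random word. The two ends of this prism have to be removed. This is the reason for splitting each label as $x+y$: the left end sees only $x$ and the right end sees only $y$.

\begin{prop}\label{prop:E}
Let $N\geq2p$ and $T\geq1$ be integers. There are linear maps $E=E_{N,T}\colon C_n(\Ac^*)\to C_{n+1}(\Bc^*)$, for $n\geq1$, such that for every $n$-simplex $s$ of length at most $D$:
\begin{enumerate}
\item $\|Es\|\leq2(n+1)$, and the simplices in $Es$ have length at most $C(N+1)^{T+D}$, where $C$ depends only on $p$;
\item $\Psi Es=s$;
\item $\|\partial Es+E\partial s\|\leq2n\big(\sqrt{2p/N}+2D/T\big)$ if $n\geq2$.
\end{enumerate}
\end{prop}

\begin{proof}
Define balanced words without indices as follows. The word $V_0$ is empty, and $V_{t+1}$ is the concatenation of $N$ copies of $\langle V_t\rangle$. Then $|V_t|\leq2(N+1)^t$. The copies of $V_t$ that arise in this recursion are the \emph{blocks of level $t$}.

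Let $t\geq1$, and let $s=[u_1|\dots|u_n]$, where the $u_i$ are non-empty words over $\Z/p$. For the moment we allow $0$ as a letter. Put $t_i=t+|u_1\cdots u_i|$. Make the following random choices in $V_{t_n}$.
\begin{itemize}
\item Choose a block $J_0$ of level $t$ uniformly. Let $J_i$ be the block of level $t_i$ that contains it.
\item Exactly $|u_1\cdots u_n|$ matched pairs enclose $J_0$. Give the $k$-th of them, counted from the inside, indices $(x,y)$ that are uniform subject to $x+y$ being the $k$-th letter of $u_1\cdots u_n$.
\item Give all other brackets uniform indices.
\end{itemize}
The choices of indices are independent. Encode the result as a word in $\Bc^*$, and let $l_i,r_i$ be the ends of $J_i$. Then $l_n<\dots<l_0<r_0<\dots<r_n$. Let $\lambda_t(s)$, $\rho_t(s)$ and $P_t(s)$ be the expectations, in $C_*(\Bc^*)$, of the chains
\[
(l_0,\dots,l_n),\qquad(r_0,\dots,r_n),\qquad\sum_{i=0}^n(-1)^i(l_0,\dots,l_i,r_i,\dots,r_n).
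\]
Let $s^0$ be obtained from $s$ by replacing every letter by $0$. For a simplex $s$ over $\Ac$ we define
\[
Es=\frac1T\sum_{t=1}^T\big(P_t(s)-P_t(s^0)\big).
\]
Property (1) is immediate.

For (2), consider the $i$-th term of the prism. If $i<n$, then $r_i$ is an inner position of this simplex. Every tile that surrounds $r_i$ starts before $l_i$, since $J_i$ is balanced. So $\Jc(\tau)$ is empty and $\Psi$ kills the term.

For $i=n$ the positions are $l_n<\dots<l_0<r_n$, and the inner ones are $l_{n-1},\dots,l_0$. The tiles in $J_n$ that surround $l_j$ are the pairs enclosing $J_j$. So $\Jc(Y)$ depends only on $\min Y$, and the only flag that can contribute is $\{l_0\}\subset\{l_0,l_1\}\subset\cdots$. It contributes $[u_1|\dots|u_n]$ for $s$, and zero for $s^0$. The sign is the product of $(-1)^n$ from the prism, $(-1)^{n(n+1)/2}$ from sorting the positions, and $(-1)^{n(n-1)/2}$ from the flag. This product is $1$.

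For (3), we expand $\partial P_t(s)$ by the prism identity. First consider the two ends. The word between $l_n$ and $l_0$ contains only the opening bracket of each pair enclosing $J_0$. So its indices are independent and uniform, whatever the letters of $s$ are. Thus $\lambda_t(s)=\lambda_t(s^0)$, and likewise $\rho_t(s)=\rho_t(s^0)$. These terms cancel in $\partial Es$.

Next consider the prism with $J_i$ omitted. For $1\leq i\leq n$ its expectation is exactly $P_t(d_is)$. For $i=n$ this uses that the prism depends only on the word inside $J_{n-1}$.

For $i=0$ we compare with $P_{t_1}(d_0s)$. In both experiments $J_1$ is uniform, and given $J_1$ the indices outside it have the same law and are independent of those inside. In the experiment for $d_0s$ the indices inside $J_1$ are uniform. In the experiment for $s$ they have density
\[
f=p^{|u_1|}\cdot\big(\text{proportion of the level $t$ blocks in $J_1$ whose enclosing pairs in $J_1$ spell $u_1$}\big)
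\]
with respect to the uniform law, under which $\mathbb Ef=1$. Two independent uniform blocks of level $t$ in $J_1$ share at least $j$ enclosing pairs with probability at most $N^{-j}$. If they share exactly $j$, they both spell $u_1$ with probability $p^{j-2|u_1|}$. Hence
\[
\mathbb Ef^2\leq\sum_{j\geq0}(p/N)^j\leq1+2p/N,\qquad\text{and so}\qquad\mathbb E|f-1|\leq\sqrt{2p/N}.
\]
The prism with $J_0$ omitted has norm at most $n$. So its expectation is within $n\sqrt{2p/N}$ of $P_{t_1}(d_0s)$.

Finally, $0\leq t_1-t\leq D$. So the averages of $P_{t_1}(d_0s)$ and of $P_t(d_0s)$ over $1\leq t\leq T$ differ by at most $2nD/T$. Adding these errors for $s$ and for $s^0$ gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:suspension}}\label{subsec:proofB}
Fix a non-principal ultrafilter $\mathcal U$. For a bounded cochain $\omega$ of degree $n\geq1$ on $\Ac^*$, and a bounded cochain $\omega'$ of degree $n+1$ on $\Bc^*$, put
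\[
S\omega=\omega\circ\Psi,\qquad R\omega'(s)=\lim_{j\to\mathcal U}\omega'(E_{j,j}s).
\]
Both operators are bounded. They anticommute with $\delta$ by Propositions \ref{prop:psi} and \ref{prop:E}(3), and $RS=\id$ by Proposition \ref{prop:E}(2). So for $n\geq2$ they induce bounded maps
\begin{equation}\label{eq:monoid}
\Hrm^n_b(\Ac^*)\xrightarrow{\ S\ }\Hrm^{n+1}_b(\Bc^*)\xrightarrow{\ R\ }\Hrm^n_b(\Ac^*),\qquad RS=\id .
\end{equation}
Now take $\Ac=\Sc^\pm$ and define
\[
\mathsf S[\omega]=\big[(S(\omega\circ e))^\sharp\big],\qquad
\mathsf R[\omega']=\big[R(\omega'|_{\Bc^*})\circ\varrho\big].
\]
Restriction undoes $\sharp$, so $\mathsf R\mathsf S[\omega]=[\omega\circ e\varrho]$. This equals $[\omega]$, because $e\varrho$ is boundedly homotopic to the identity.\qed

\section{Proof of Theorems \ref{thm:growth}(2) and \ref{thm:annihilator}}\label{sec:proofs}

\subsection{Extremal cocycles}

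\begin{defn}\label{def:extremal}
A bounded real cocycle $\omega$ of degree $n\geq3$, on $F$ or on a free monoid, is \emph{extremal} if there is a constant $C$ with the following property. For every integer $K\geq C$ there is an $n$-chain $z$ with
\[
\|z\|\leq C,\qquad\|\partial z\|\leq C/K,\qquad|\omega(z)|\geq1/C,
\]
all of whose simplices have length at most some $D\geq1$ with $\Lg_{n-2}(D)\leq CK$.
\end{defn}

The induction starts from the classical volume class of a fibred hyperbolic $3$-manifold; compare \cite{Yoshida,Soma97}.

\begin{lemma}\label{lem:volume}
There is an extremal $3$-cocycle on $F$.
\end{lemma}

\begin{proof}
Since $F$ retracts onto $\langle\att,\btt\rangle$, we may assume that it has rank two. The automorphism $f\colon\att\mapsto\att\btt$, $\btt\mapsto\btt\att\btt$ fixes $w=\att\btt\att^{-1}\btt^{-1}$. The group $\Gamma=F\rtimes\langle t\rangle$, with $tgt^{-1}=f(g)$, is the fundamental group of the figure-eight knot complement $M$. Its peripheral subgroup is $\Lambda=\langle w,t\rangle$.

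We use the following facts from \cite[Chapters 4 and 6]{Thurston}. The manifold $M$ is hyperbolic of finite volume. Let $\xi\in\partial\mathbb H^3$ be the fixed point of $\Lambda$, and let $\omega(x_0,\dots,x_3)$ be the signed volume of the ideal tetrahedron on $x_0\xi,\dots,x_3\xi$. Then $\omega$ is a bounded cocycle on $\Gamma$ that vanishes on $\Lambda$. Its value on the relative fundamental class in $\Hrm_3(\Gamma,\Lambda)$ is $\pm\operatorname{vol}(M)$.

Since $t\xi=\xi$, the restriction of $\omega$ to $F$ is $f$-invariant. As $w$ is a commutator, there is $\Sigma\in C_2(F)$ with $\partial\Sigma=[w]$. As $\Hrm_2(F)=0$, there is $y\in C_3(F)$ with $\partial y=f_*\Sigma-\Sigma$.

Let $\Pi$ be the prism operator on $C_*(\Gamma)$ given by the vertex maps $x\mapsto x$ and $x\mapsto xt^{-1}$. On $C_*(F)$ it satisfies $\partial\Pi+\Pi\partial=f_*-\id$. Hence
\[
\partial(y-\Pi\Sigma)=\Pi[w]=[t^{-1}|w]-[w|t^{-1}],
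\]
which is a fundamental cycle of the torus group $\Lambda$. Since $\Hrm_3(\Gamma)=0$, the chain $y-\Pi\Sigma$ represents the relative fundamental class up to sign. Every simplex of $\Pi\Sigma$ has two vertices $x$ and $xt^{-1}$, so $\omega(\Pi\Sigma)=0$. Thus $|\omega(y)|=\operatorname{vol}(M)>0$.

Now put $z=\frac1K\sum_{i=0}^{K-1}f_*^iy$. Then $\|z\|\leq\|y\|$, $\omega(z)=\omega(y)$ and $\partial z=\frac1K(f_*^K\Sigma-\Sigma)$. The simplices of $z$ have length at most $C3^K$.
\end{proof}

\begin{lemma}\label{lem:step}
If $\omega$ is an extremal $n$-cocycle on $\Ac^*$, then $S\omega$ is an extremal $(n+1)$-cocycle on $\Bc^*$.
\end{lemma}

\begin{proof}
Let $K$, $z$ and $D$ be as in Definition \ref{def:extremal}. As $\Lg_{n-2}(K)\leq K$, we may assume that $D$ is an integer with $D\geq K$. Put $z'=E_{N,T}z$ with $N=2pK^2$ and $T=DK$. By Proposition \ref{prop:E},
\[
\|z'\|\leq C,\qquad S\omega(z')=\omega(z),\qquad\|\partial z'\|\leq2n\|\partial z\|+\frac{6n}K\|z\|\leq\frac CK .
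\]
The simplices of $z'$ have length at most $D'=\exp(CD^3)$. Now $\Lg_2(D')\leq C\Lg_1(D)$. Applying $\Lg_{n-3}$ gives $\Lg_{n-1}(D')\leq C\Lg_{n-2}(D)\leq CK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}(2)]
For $n=2$, let $\phi$ be the Brooks quasimorphism of the word $\att\btt$ and put $\omega=\delta\phi$. A primitive $\beta$ differs from $\phi$ by a homomorphism. So $\beta((\att\btt)^K)-\beta(\att^K)-\beta(\btt^K)=K$, which gives linear growth.

For $n\geq3$ we first produce an extremal $n$-cocycle on $F$. For $n=3$, take the cocycle $\omega_3$ of Lemma \ref{lem:volume}. Its pull-back $\omega_3\circ e$ is extremal on $(\Sc^\pm)^*$. Indeed, we may replace $z$ by $\varrho z$, since $|\omega_3(e\varrho z)-\omega_3(z)|\leq C\|\partial z\|$. For $n\geq4$, Lemma \ref{lem:step} shows that $S^{n-3}(\omega_3\circ e)$ is extremal on $\Bc^*$. Here all suspensions after the first use the alphabet $\Ac=\Bc$. Applying $\sharp$ extends this cocycle to an extremal cocycle on $F$.

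Let $\omega$ be extremal of degree $n$ with constant $C$, and let $\delta\beta=\omega$. For large $L$, put $K=\lfloor\Lg_{n-2}(L)/C\rfloor$ and take the corresponding chain $z$. Its simplices, and hence their faces, have length at most $L$. So
\[
\frac1C\leq|\omega(z)|=|\beta(\partial z)|\leq\frac CK\max_{\text{length}\,\leq L}|\beta| .
\]
This is the required bound.
\end{proof}

\begin{rmk}\label{rmk:filling}
Theorem \ref{thm:growth} has a dual form. Let $\zeta\in C_{n-1}(F)$ be a boundary whose simplices have length at most $L$. With $G$ as in Subsection \ref{subsec:upperproof}, the chain $G\zeta$ fills $\zeta$ and has norm at most $C\Lg_{n-2}(L)\|\zeta\|$. This factor is optimal up to a constant. For $n\geq3$ take $\zeta=\partial z$ with $z$ as above. Since $\omega$ is a coboundary, it takes the same value on all fillings of $\zeta$, so they all have norm at least $1/(C\|\omega\|_\infty)$. For $n=2$ take $\zeta=[(\att\btt)^K]-[\att^K]-[\btt^K]$.
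\end{rmk}

\subsection{Localised cocycles}
Let $\dot C_n(\Ac^*)$ have as basis the pairs $(s,v)$, where $s$ is an $n$-simplex and $v$ is an occurrence of a letter in $s$. Its boundary is $\partial(s,v)=\sum(-1)^i(d_is,v)$, where a term is omitted if the face does not contain $v$.

\begin{defn}
A cocycle $\omega$ on $\Ac^*$ is \emph{localised} if there is a cocycle $\dot\omega$ on $\dot C_*(\Ac^*)$ with
\[
\omega(s)=\sum_v\dot\omega(s,v)\qquad\text{and}\qquad\sup_s\sum_v|\dot\omega(s,v)|<\infty .
\]
\end{defn}

\begin{lemma}\label{lem:locS}
If $\omega$ is localised of degree $n\geq2$, then so is $S\omega$.
\end{lemma}

\begin{proof}
Suppose that $v$ is the first letter of a tile $J$ in $s$ with non-empty label. Let $\dot\Psi(s,v)$ be the sum of those terms of $\Psi s$ to which $J$ contributes a letter, with that letter marked. In all other cases put $\dot\Psi(s,v)=0$.

We claim that $\partial\dot\Psi=-\dot\Psi\partial$. If no such tile $J$ exists in $s$, both sides vanish on $(s,v)$. Otherwise, label each tile of $s$ with non-empty label by a new letter of its own, and apply Proposition \ref{prop:psi} to this labelling. All simplices that arise have no repeated letter. On the subcomplex of such simplices there is a chain map to $\dot C_*(\Ac^*)$ that restores the original labels, marks the letter of $J$, and kills the simplices not involving $J$. Applying it proves the claim.

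So $\dot\omega\circ\dot\Psi$ is a cocycle. Each letter of each term of $\Psi s$ comes from exactly one tile. Hence the sum of $\dot\omega\dot\Psi(s,v)$ over $v$ is $S\omega(s)$, and the sum of the absolute values is at most $n!$ times the bound for $\dot\omega$.
\end{proof}

The next lemma is the argument of \cite[Section 4]{BF}, with edges in place of fundamental domains.

\begin{lemma}\label{lem:loccup}
Let $\omega$ be a localised $n$-cocycle on $\Bc^*$, and let $\gamma$ be a bounded cocycle of degree $q\geq1$ on $F$ with values in a normed module. Then $\omega^\sharp\smile\gamma$ has a bounded primitive.
\end{lemma}

\begin{proof}
Let $\epsilon$ be an oriented edge of the Cayley tree labelled $\att$ or $\btt$, and let $o(\epsilon)$ be its origin. Let $(x_0,\dots,x_n)$ be a straight tuple with class $s$. If the geodesic from $x_0$ to $x_n$ traverses $\epsilon$ in the positive direction, assign to this tuple the number $2\dot\omega(d_*s,v)$, where $v$ is the letter read along $\epsilon$. Otherwise assign $0$. This defines a cocycle on straight tuples. Composing it with $\varrho$ gives a cocycle $\omega_\epsilon$ on $\widetilde C_n(F)$.

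For each tuple $\sigma$, only finitely many $\omega_\epsilon(\sigma)$ are non-zero. We have
\[
\omega_{g\epsilon}(g\sigma)=\omega_\epsilon(\sigma),\qquad\sum_\epsilon\omega_\epsilon=\omega^\sharp,\qquad\sup_\sigma\sum_\epsilon|\omega_\epsilon(\sigma)|<\infty .
\]
Put $\gamma_\epsilon(y_1,\dots,y_q)=\gamma(o(\epsilon),y_1,\dots,y_q)$, so that $\delta\gamma_\epsilon=\gamma$. Then $\sum_\epsilon\omega_\epsilon\smile\gamma_\epsilon$ is bounded and equivariant, and its coboundary is $(-1)^n\omega^\sharp\smile\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:annihilator}]
For a bounded real sequence $\mathbf t=(t_j)_{j\geq1}$ and $u\in\Bc^*$, put
\[
\nu_{\mathbf t}(u)=\sum_jt_j\cdot\#\{\text{occurrences of }\att\btt^j\att\text{ in }u\}.
\]
A position lies strictly inside at most one such occurrence, so $\|\delta\nu_{\mathbf t}\|_\infty\leq\|\mathbf t\|_\infty$. The cocycle $\delta\nu_{\mathbf t}$ is localised. Indeed, let $\dot\nu([u],v)=t_j$ if an occurrence of $\att\btt^j\att$ in $u$ starts at $v$, and let it be $0$ otherwise. Then $\delta\dot\nu$ has the required properties.

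Suppose that $\beta$ is bounded and that $\psi=\nu_{\mathbf t}-\beta$ satisfies $\|\delta\psi\|_\infty\leq\eta$. Then $|\psi(u^k)/k-\psi(u)|\leq\eta$ for all $u$ and $k$. Letting $k\to\infty$ gives
\[
|\psi(\att)|\leq\eta,\qquad|\psi(\btt^j)|\leq\eta,\qquad|\psi(\att\btt^j)-t_j|\leq\eta .
\]
Hence $|t_j|\leq4\eta$. So $\mathbf t\mapsto[\delta\nu_{\mathbf t}]\in\Hrm^2_b(\Bc^*)$ is bi-Lipschitz.

Now consider
\[
\mathbf t\longmapsto\big[(S^{n-2}\delta\nu_{\mathbf t})^\sharp\big]\in\Hrm^n_b(F,\R).
\]
The maps $S$ and $\sharp$ are bounded and have bounded left inverses, by \eqref{eq:monoid} and Subsection \ref{subsec:aligned}. So this map is bi-Lipschitz too. By Lemmas \ref{lem:locS} and \ref{lem:loccup}, its image annihilates every bounded class of positive degree.
\end{proof}

\end{document}
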